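# Classification of the Invariant Measures for a Stochastic PDE Driven by Arbitrarily Degenerate Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all invariant measures of the real Ginzburg–Landau equation on an interval, for every non-zero additive Wiener noise with values in $H^1$. A single Brownian motion is allowed, and no bracket condition is imposed. There are finitely many ergodic measures. One has all the odd reflection symmetries of the noise, and there are two more for each smaller symmetry class whose Lyapunov exponent is positive. In particular, the invariant measure is unique if and only if the top Lyapunov exponent of the first measure is at most zero. For weak noise, the exact number of ergodic measures is given by a count of divisors.

**Contents**

1. Introduction
2. Preliminaries on the Flow and the Order
3. Controllability
4. Comparable Points and Proof of Theorem 1.1
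5. Rigidity of Trapping Sets
6. The Lyapunov Exponents
7. Proofs of the Preliminary Results

## 1 Introduction

This paper is about the real Ginzburg–Landau equation with additive noise,
$$du=\bigl(\Delta u+F(u)\bigr)\,dt+dW(t),\qquad F(u)=\beta u-u^3,\qquad W(t)=\sum_j g_jB_j(t).\tag{1.1}$$
Here $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and the $B_j$ are independent real Brownian motions. The constant $\beta>0$ is arbitrary, which amounts to allowing domains of any length. The phase space $X$ is one of three subspaces of $C(\mathbb T)$, with the supremum norm $\|\cdot\|$:

- (N) the even functions, which give the Neumann problem on $[0,\pi]$;
- (D) the odd functions, which give the Dirichlet problem on $[0,\pi]$;
- (P) all of $C(\mathbb T)$.

In case (P), and only there, we assume that the noise has no *antiperiod*: there is no $\ell$ with $g_j(\cdot+\ell)=-g_j$ for all $j$. Otherwise the profiles $g_j\in X$ need only satisfy
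$$0<\sum_j\|g_j\|_{H^1}^2<\infty.\tag{1.2}$$
Solutions lie in $H^1$ at positive times, so using $X\cap H^1$ as phase space gives the same invariant measures.

Eckmann and Hairer [EH] proved uniqueness of the invariant measure in case (N) when all sufficiently high modes are forced, with amplitudes between two nearby powers of the frequency. Under (1.2) alone uniqueness can fail. Our aim is to find all the invariant measures.

The answer is expressed through symmetries. Call $y\in\mathbb T$ a *node* of $u$ if $u(2y-x)=-u(x)$ for all $x$. Let $Z_*$ be the set of common nodes of the $g_j$, and let $Z(u)$ be the set of points of $Z_*$ which are nodes of $u$. Put
$$\mathcal Z=\{Z(u):u\in X\},\qquad X_Z=\{u\in X:Z(u)\supset Z\}.$$
A non-zero continuous function has finitely many nodes, and the reflection about a node permutes them. Hence $\mathcal Z$ is finite, and each $Z\in\mathcal Z$ consists of $2m$ equally spaced points, with $m=m(Z)\ge0$. We will see that $Z(u)$ is constant along solutions.

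In cases (N) and (D), $Z$ is determined by $m$. Say that a frequency is *forced* if it occurs in the Fourier series of some $g_j$.

- In case (D), the values of $m$ are the divisors of the greatest common divisor $n$ of the forced frequencies.
- In case (N), they are $0$ and those $m\geq1$ of which all forced frequencies are odd multiples.

In both cases $Z_*$ corresponds to the largest value.

**Theorem 1.1.** *Assume (1.2).*

(A) *The space $X_{Z_*}$ carries exactly one invariant probability measure $\mu_*$. The stochastic flow $\Phi^t$ of (1.1) satisfies, for some $C,c>0$,*
$$\mathbb E\sup_{\xi,\eta\in X_{Z_*}}\|\Phi^t\xi-\Phi^t\eta\|\le Ce^{-ct},\qquad t\ge1.\tag{1.3}$$

(B) *For $Z\in\mathcal Z$ and $\mu_*$-almost every $\xi$, the limit*
$$\lambda_Z=\lim_{t\to\infty}\frac1t\log\|D\Phi^t(\xi)\|_{\mathcal L(X_Z)}$$
*exists almost surely and is a constant. For $Z\ne Z_*$, the set $\{u:Z(u)=Z\}$ carries exactly two ergodic invariant measures if $\lambda_Z>0$, and none if $\lambda_Z\le0$. The number of ergodic invariant measures of (1.1) is therefore*
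$$1+2\,\#\{Z\in\mathcal Z: Z\neq Z_*,\ \lambda_Z>0\}.$$

(C) *The invariant measure is unique if and only if the top Lyapunov exponent of $\mu_*$ in $X$ is at most zero. In that case $\mathbb E\sup_{\xi,\eta\in X}\|\Phi^t\xi-\Phi^t\eta\|\to0$.*

For weak noise we can find the sign of every exponent.

**Theorem 1.2.** *One always has $\lambda_Z\le\beta-m(Z)^2$. If $W$ is replaced by $\sigma W$ with $\sigma>0$ small enough, then $\lambda_Z>0$ for every $Z\neq Z_*$ with $m(Z)^2<\beta$.*

**Important Remark.** The noise may have rank one, change sign, and vanish outside an arbitrarily short interval. The critical case $\lambda_Z=0$ is included.

Take for instance the equation of [EH], which is case (N) with $\beta=1$. If $0$ is forced, or if two forced frequencies contain different powers of $2$, then $Z_*=\emptyset$ and the invariant measure is unique and exponentially attracting. This includes every noise allowed in [EH]. For all other noises there are either one or three ergodic measures, and three when the noise is weak.

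In case (D) there are at most $2d(n)-1$ ergodic measures, where $d(n)$ is the number of divisors of $n$. The bound is attained for large $\beta$ and weak noise. For example, the single profile $\sigma\sin6x$ gives exactly seven if $\beta>9$ and $\sigma$ is small.

The proof has three main steps. First, we construct a control which contracts the whole phase space to one point $u_*$. This point lies in the support of every invariant measure, so arguments which separate the supports of ergodic measures cannot be used. Second, we show that from a point $\xi$ one can reach a point strictly above or strictly below $u_*$, for a natural order on $X_{Z(\xi)}$. This is the central step. If it failed, the reachable set would lie in an analytic hypersurface, and Lie brackets tangent to that set would produce an extra node of $\xi$. It follows that every ergodic measure is the largest or the smallest one on some $X_Z$. Third, we show that these two differ exactly when $\lambda_Z>0$.

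We close with a comparison to other work. Hairer [Ha] obtained exponential mixing in the setting of [EH]. Hairer and Mattingly [HM2, Sect. 8.4] proved uniqueness on the circle for finitely many smooth profiles satisfying a Hörmander condition. Butkovsky and Scheutzow [BS] showed that one Brownian motion with a strictly positive profile suffices; they also allow other nonlinearities and dimensions. Liu, Xiang and Zhang [LXZ] proved exponential mixing in case (D) when sufficiently many modes of a subinterval are forced. These are sufficient conditions for uniqueness, and for (1.1) they all fall in the case $X_{Z_*}=X$ of Theorem 1.1.

Hairer and Mattingly [HM1, Sect. 5] asked, for the Navier–Stokes equations, what happens outside a proper invariant subspace containing the noise. Non-uniqueness caused by a positive transverse exponent is known for several finite-dimensional systems [CH, BBP, HS]. Liu, Liu and Shi [LLS] recently proved non-uniqueness at small viscosity for the Navier–Stokes equations forced on one Fourier shell other than the lowest. Section 6.1 uses the same principle. For a fixed point of a finite-dimensional diffusion, the dichotomy including the critical case goes back to Baxendale [Ba]. The contribution of the present paper is the complete list of ergodic measures of (1.1), with an exact criterion for uniqueness at every value of the parameters. We do not treat case (P) with antiperiodic noise, and we do not prove the strong Feller property obtained in [EH].

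## 2 Preliminaries on the Flow and the Order

The facts in this section are standard. Their proofs are given in Section 7.

A *path* is a function $z\in C([0,T],H^1)$ with $z(0)=0$, and $|z|_T=\sup_{t\le T}\|z(t)\|_{H^1}$. Let $G$ be the closed span of the $g_j$ in $H^1$. A *control* is a path with values in $G$. The law of $W$ has full support in the space of controls. By Fourier series,
$$\|\Delta e^{t\Delta}h\|\le Ct^{-3/4}e^{-t/2}\|h\|_{H^1}.\tag{2.1}$$
Hence $\tilde z(t)=z(t)+\int_0^t\Delta e^{(t-s)\Delta}z(s)\,ds$ satisfies $\|\tilde z(t)\|\le C|z|_t$. For $\xi\in C(\mathbb T)$ we define $\Phi^t_z\xi=\tilde z(t)+v(t)$, where
$$\partial_tv=\Delta v+F(v+\tilde z),\qquad v(0)=\xi.$$
Then $\Phi^t=\Phi^t_W$ is the flow of (1.1), and $S^t=\Phi^t_0$ is the flow without noise. We write $\mathcal P^t$ for the Markov semigroup.

**Proposition 2.1.**

(A) *One has $\|\Phi^t_z\xi\|\le C\bigl(1+|z|_t+\min\{\|\xi\|,t^{-1/2}\}\bigr)$.*

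(B) *On bounded sets, $\Phi_z^t\xi$ is Lipschitz in $(z,\xi)$, uniformly for $t\le T$. For $t>0$, $v(t)\in C^1$ depends continuously on $(z,\xi)$, and its $C^1$ norm is bounded in terms of $t$ and $|z|_t$ alone.*

(C) *The map $\Phi^t_z$ is injective and real analytic.*

(D) *The function $(t,x)\mapsto(S^t\xi)(x)$ is real analytic for $t>0$.*

By (A), applied on $[t-1,t]$, every moment of $\sup_\xi\|\Phi^t\xi\|$ is bounded uniformly in $t\ge1$. We use this without further comment. For $y\in Z_*$, the map $u\mapsto-u(2y-\cdot)$ commutes with $\Phi^t_z$ for every control $z$. Injectivity then gives $Z(\Phi_z^t\xi)=Z(\xi)$.

Fix $Z\in\mathcal Z$. Let $e_Z=1$ if $Z=\emptyset$, and $e_Z(x)=\sin m(x-y)$ for a chosen $y\in Z$ otherwise. Then $e_Z\in X_Z$ and $\Delta e_Z=-m^2e_Z$. On $X_Z$ we set
$$u\preceq u'\iff (u'-u)\,e_Z\ge0,\qquad \langle u\rangle=\int ue_Z\Big/\int e_Z^2 .$$

Let $U^t_c$ be the solution operator of $\partial_tw=\Delta w+c(t,x)w$. The difference of two solutions $u,u'$ with the same path solves this equation with $c=\beta-u^2-uu'-u'^2\le\beta$. The derivative of the flow corresponds to $c=F'(u)$.

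**Lemma 2.2.** *Let $c,c'\le\beta$ be continuous, and suppose that multiplication by $c(t)$ and $c'(t)$ preserves $X_Z$. For $w\succeq0$,*
$$0\preceq U^t_cw\preceq\exp\Bigl(\int_0^t\sup_x(c-c')\,ds\Bigr)U^t_{c'}w,\tag{2.2}$$
$$C^{-1}\exp\Bigl(-\int_0^1\|c\|\,ds\Bigr)\langle w\rangle e_Z\preceq U^1_cw\preceq C\langle w\rangle e_Z.\tag{2.3}$$
*The same holds on $C(\mathbb T)$ with its usual order and $e_Z=1$.*

In particular the flow preserves $\preceq$, and its Lipschitz constant is at most $e^{\beta t}$.

**Lemma 2.3.** *Let $\xi\preceq\eta$ be distinct points of $X_Z$. There are $\vartheta\in X_Z$ and neighbourhoods $\mathcal U$ of $\xi$ and $\mathcal V$ of $\eta$ in $X_Z$ such that $\Phi^1\mathcal U\preceq\vartheta\preceq\Phi^1\mathcal V$ with positive probability.*

We extend $W$ to negative times. The next construction is the usual one for monotone random systems [Ch, FGS].

**Lemma 2.4.** *There are stationary solutions $a_Z^-\preceq a_Z^+$ in $X_Z$, each a fixed function of the past increments of $W$, with the following properties.*

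(A) *Their laws $\mu_Z^\pm$ are ergodic invariant measures.*

(B) *Every invariant measure $\mu$ on $X_Z$ satisfies $\int\langle u\rangle d\mu_Z^-\le\int\langle u\rangle d\mu\le\int\langle u\rangle d\mu_Z^+$. Equality on either side implies equality of the two measures.*

(C) *One has $\operatorname{diam}\Phi^tX_Z=\lim_{R\to\infty}\|\Phi^t(Re_Z)-\Phi^t(-Re_Z)\|$. As $t\to\infty$, the moments of this diameter converge to those of $\|a_Z^+(0)-a_Z^-(0)\|$.*

## 3 Controllability

**Definition 3.1.** A non-empty closed set $K\subset X$ is *trapping* if $\Phi^t_zK\subset K$ for all $t$ and all controls $z$.

The support of an invariant measure is trapping. A trapping set is invariant under $S^t$. It is also invariant under translation by any $g\in G$: take $z(t)=tg/T$ and let $T\to0$.

**Theorem 3.2.** *There is an $f\in X_{Z_*}\cap H^1$ such that the flow $\Gamma^t$ of $\partial_tu=\Delta u+F(u)+f$ has the following properties.*

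(A) *It has a unique equilibrium $u_*$, and $u_*\in X_{Z_*}$. The operator $L=\Delta+F'(u_*)$ is strictly negative, and $\sup_\xi\|\Gamma^t\xi-u_*\|\le Ce^{-ct}$ for $t\ge1$.*

(B) *Every trapping set is invariant under $\Gamma^t$, and so contains $u_*$.*

(C) *Let $\varepsilon>0$. For all large $T$, with positive probability, $\Phi^T$ maps $X$ into the $\varepsilon$-ball around $u_*$ and has Lipschitz constant at most $\varepsilon$.*

*Proof.* Fix a non-zero $g\in G$ and $\delta\in(0,\|g\|)$. Let $\phi$ be smooth and odd, zero on $[0,\delta]$ and positive on $(\delta,\infty)$. We take $f=\kappa\phi(g)$ with $\kappa$ large.

**Step 1.** We show that the force $f$ can be imitated by controls. This is a version of the saturation method [AS, GHM]. Fix $T$ and $R$, and put
$$d(z,z')=\sup_{\|\xi\|\le R}\Bigl\{\|\Phi^T_z\xi-\Phi^T_{z'}\xi\|+\Bigl(\int_0^T\|\Phi^t_z\xi-\Phi^t_{z'}\xi\|^2dt\Bigr)^{1/2}\Bigr\}.$$
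Uniform convergence of paths implies convergence for $d$. Call a finite-dimensional space $E\subset H^1$ *accessible* if every $E$-valued path is a $d$-limit of controls. The space $\mathbb Rg$ is accessible. We claim that if $E$ is accessible and $h\in E$, then so is $E+\mathbb Rh^3$.

It suffices to approximate $z-\theta h^3$, where $z$ is an $E$-valued path and $\theta$ is a real $C^1$ function, zero at $0$ and constant near $T$. Cut $[0,T]$ into $k$ equal intervals. On each, let $\zeta_k$ be a continuous bump of one sign and of width $T/k^2$, such that $\int\zeta_k^3$ equals the increment of $\theta$. Then $\zeta_k$ is bounded in $L^3$ and tends to $0$ in $L^2$. For large $k$ it vanishes on a fixed neighbourhood of $T$. Moreover $\theta_k(t)=\int_0^t\zeta_k^3\,ds$ tends uniformly to $\theta$.

Write $\widetilde{\zeta_kh}=\zeta_kh+q_k$. By (2.1) and Young's inequality, $\|q_k(\cdot)\|\to0$ in $L^3$, and $q_k(T)\to0$. Define $y_k$ by $\Phi^t_{z+\zeta_kh}\xi=y_k+\zeta_kh+q_k$, and let $z_k=z-\theta_kh^3$. Then
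$$y_k(t)=e^{t\Delta}\xi+\tilde z_k(t)+\int_0^te^{(t-s)\Delta}\bigl(F(y_k)+r_k\bigr)\,ds,$$
where $r_k=F(y_k+\zeta_kh+q_k)-F(y_k)+\zeta_k^3h^3$. The terms in $\zeta_k^3$ cancel. As long as $y_k$ stays in a fixed ball,
$$\|r_k\|\le C\bigl(|\zeta_k|+\zeta_k^2+\|q_k\|+\|q_k\|^3+\zeta_k^2\|q_k\|\bigr),$$
and the right side tends to $0$ in $L^1$. By Gronwall's lemma, $y_k\to\Phi^t_{z-\theta h^3}\xi$ uniformly in $t\le T$ and $\|\xi\|\le R$. Thus $d(z+\zeta_kh,z-\theta h^3)\to0$, which proves the claim.

Since $6h^2h'=(h'+h)^3+(h'-h)^3-2h'^3$ for any two functions $h,h'$, every odd polynomial in $g$ lies in an accessible space. The function $f$ is an $H^1$-limit of such polynomials. Hence the path $t\mapsto tf$ is a $d$-limit of controls.

**Step 2.** Let $M=\sqrt\beta$, and let $\Sigma_\pm$ be the closure of $\{\pm g>\delta\}$. We show that for large $\kappa$ every periodic solution of $v''+F(v)+f=0$ satisfies $\pm v>M$ on $\Sigma_\pm$. By symmetry it suffices to treat $\Sigma_+$. The constants in this step do not depend on $\kappa$.

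Choose a small $r>0$ such that $f\ge0$ within distance $2r$ of $\Sigma_+$, and let $x_0\in\Sigma_+$. For large $C$, the Keller–Osserman barrier $b(x)=C/(4r^2-(x-x_0)^2)$ satisfies $b\ge M$ and $b''+F(b)\le0$. At a positive maximum of $-v-b$ we would have
$$0\ge(-v-b)''\ge F(b)-F(-v)>0.$$
Hence $v\ge-C_0$ on $[x_0-r,x_0+r]$.

On this interval $v''\le C_1$ wherever $v\le M+1$. The function $\min\{v,M+1\}$ is therefore bounded, and its distributional second derivative is at most $C_1$. So it is uniformly Lipschitz on the middle half of the interval. If $v(x_0)\le M$, it follows that $-C_0\le v\le M+1$ on $[x_0-r',x_0+r']$ for a fixed $r'>0$.

Let $\chi\geq0$ be smooth and supported in $[-r',r']$, with $\chi(0)>0$. Testing the equation gives
$$\kappa\int\phi(g(x))\chi(x-x_0)\,dx\le C.$$
The integral is a positive continuous function of $x_0\in\Sigma_+$, so this is impossible for large $\kappa$.

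**Step 3.** Fix such a $\kappa$. We show that every equilibrium $v$ is linearly stable. By Step 2, $f$ vanishes near the set $\{|v|\le M\}$. At a point where $|v|=M$ we have $v'\neq0$, since otherwise $v$ would be constant up to the support of $f$. So $\{|v|<M\}$ consists of finitely many intervals. On each of them
$$v'^2=\tfrac12(\beta-v^2)^2+\omega^2$$
for some constant $\omega>0$, and $v''=0$ at the endpoints.

Put $\psi=|v'|/\omega$ on these intervals and $\psi=1$ elsewhere. Then $\psi$ is positive, $C^1$ and piecewise $C^2$. The function $\psi''+F'(v)\psi$ vanishes on the intervals and is at most $-2\beta$ on their complement, which has positive measure. Integrating it against the positive ground state of $\Delta+F'(v)$ shows that this operator is strictly negative.

**Step 4.** The flow $\Gamma^t$ has precompact orbits and the strict Lyapunov function $\int\bigl(\frac12v'^2+\frac14(v^2-\beta)^2-fv\bigr)$. Every orbit thus accumulates at an equilibrium, and converges to it by Step 3. The basins of the equilibria are open and partition the connected space $C(\mathbb T)$, so there is only one equilibrium $u_*$. It lies in $X_{Z_*}$ because $\Gamma^t$ preserves this space. By Proposition 2.1 (A), all solutions lie between two fixed constants at time $1$. Comparison and linear stability now give (A), and Step 1 gives (B).

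With positive probability $|W|_1\le1$, and then $\Phi^1$ maps $X$ into a fixed ball $\{\|\xi\|\le R\}$. On this ball, (A) and (2.2) give $\|D\Gamma^T(\xi)\|\le C\|e^{TL}\|\le Ce^{-cT}$. If a control $z$ is $d$-close to $tf$, then $\Phi^T_z$ is uniformly close to $\Gamma^T$ on the ball. The potentials $F'(\Phi_z^t\xi)$ and $F'(\Gamma^t\xi)$ are also close in $L^1([0,T],C(\mathbb T))$, so $\|D\Phi^T_z(\xi)\|\le2Ce^{-cT}$. By Step 1, these controls contain a non-empty open set. This proves (C). ∎

## 4 Comparable Points and Proof of Theorem 1.1

The classification rests on the following result, which is proved in Section 5.

**Theorem 4.1.** *Let $K\subset X_Z$ be a trapping set which contains a point $\xi$ with $Z(\xi)=Z$. Then $K$ contains a point $\eta\ne u_*$ with $\eta\succeq u_*$ or $\eta\preceq u_*$.*

*Proof of Theorem 1.1 (A).* Take $Z=Z_*$. The closure of the set of points reachable from $u_*$ by controls is trapping. Theorem 4.1 gives a point $\eta$ in it, and we apply Lemma 2.3 to the pair formed by $u_*$ and $\eta$.

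By Theorem 3.2 (C), at any large time all of $X_Z$ is near $u_*$ with positive probability. From there, following a fixed control, it can be brought near $\eta$. Hence there are $T$ and $p>0$ such that both events $\{\Phi^TX_Z\preceq\vartheta\}$ and $\{\Phi^TX_Z\succeq\vartheta\}$ have probability at least $p$.

We now use the splitting argument of Dubins and Freedman [DF]; see also [BS]. If $\varphi$ is bounded and increasing on $X_Z$, so is $\mathcal P^T\varphi$, and
$$p\,\varphi(\vartheta)+(1-p)\inf\varphi\le\mathcal P^T\varphi\le p\,\varphi(\vartheta)+(1-p)\sup\varphi.$$
Thus $\operatorname{osc}\mathcal P^T\varphi\le(1-p)\operatorname{osc}\varphi$. The function $\mathcal P^1\langle\cdot\rangle$ is bounded and increasing, so $\operatorname{osc}\mathcal P^t\langle\cdot\rangle$ decays exponentially. By (2.3) and Lemma 2.4 (C),
$$\mathbb E\operatorname{diam}\Phi^{t+1}X_Z\le C\operatorname{osc}\mathcal P^t\langle\cdot\rangle.$$
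This proves (1.3). It follows that $a_{Z_*}^+=a_{Z_*}^-$, and that their law $\mu_*$ is the only invariant measure on $X_{Z_*}$. ∎

From now on, $a=a_{Z_*}^\pm$. By construction $a_Z^-\preceq a\preceq a_Z^+$ for every $Z$. The flow is injective and the time shift of the noise is ergodic. So, almost surely, either $a_Z^+(t)=a(t)$ for all $t$ or $a_Z^+(t)\ne a(t)$ for all $t$, and the alternative is not random. By the symmetry $(u,W)\mapsto(-u,-W)$, the same alternative holds for $a_Z^-$. In Section 6 we prove:

**Proposition 4.2.** *The limit $\lambda_Z$ exists, and $a_Z^+\neq a$ if and only if $\lambda_Z>0$.*

*Proof of Theorem 1.1 (B) and (C).* Let $\mu$ be ergodic. Then $Z(u)$ is $\mu$-almost surely equal to some $Z$. Apply Theorem 4.1 to the support of $\mu$, and suppose that $\eta\succeq u_*$. Since $u_*$ lies in the support of $\mu_Z^+$, Lemma 2.3 gives
$$\mu\{u\succeq\vartheta\}>0,\qquad\mu_Z^+\{u\preceq\vartheta\}>0.$$
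We can therefore choose initial points $\xi\succeq\xi'$ for which the time averages of $\langle\cdot\rangle$ converge almost surely to its means under $\mu$ and $\mu_Z^+$, respectively. Since $\Phi^t\xi\succeq\Phi^t\xi'$, we get $\int\langle u\rangle d\mu\ge\int\langle u\rangle d\mu_Z^+$. By Lemma 2.4 (B), $\mu=\mu_Z^+$. If instead $\eta\preceq u_*$, then $\mu=\mu_Z^-$.

Let $Z\ne Z_*$. If $\lambda_Z\le0$, then $\mu_Z^\pm=\mu_*$, so $\{Z(u)=Z\}$ carries no ergodic measure. If $\lambda_Z>0$, then by (2.3) the functions $a_Z^\pm-a$ vanish only on $Z$. A point of $Z(a_Z^\pm)$ is a zero of both $a_Z^\pm$ and $a$, so $Z(a_Z^\pm)=Z$. The measures $\mu_Z^\pm$ are distinct because their means of $\langle\cdot\rangle$ differ. This proves (B).

Proposition 4.2 also gives $\lambda_{Z_*}\le0$. So uniqueness holds exactly when all $\lambda_Z\le0$. The smallest element $Z_0$ of $\mathcal Z$ has $X_{Z_0}=X$, and hence $\lambda_{Z_0}=\max_Z\lambda_Z$ is the top exponent. Together with Lemma 2.4 (C), this proves (C). ∎

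## 5 Rigidity of Trapping Sets

In this section we prove Theorem 4.1. We fix $Z$ and put $I=\{x:e_Z(x)>0\}$.

### 5.1 The Koenigs Function

The side from which an orbit of $\Gamma^t$ approaches $u_*$ is detected by an analytic function. We construct it as in Koenigs' linearization theorem.

**Lemma 5.1.** *There are $\rho\in(0,1)$ and a real analytic $\Psi:X_Z\to\mathbb R$ with $\Psi\circ\Gamma^1=\rho\Psi$ such that:*

(A) *$D\Psi(\xi)w>0$ for all $\xi$ and all non-zero $w\succeq0$.*

(B) *If $\Psi(\xi)\ne0$, then for large $k$ the point $\Gamma^k\xi$ is comparable to $u_*$ and different from it.*

*Proof.* The top eigenvalue $\rho<1$ of $e^L=D\Gamma^1(u_*)$ on $X_Z$ is simple, with an eigenfunction $\psi$ satisfying $C^{-1}e_Z\preceq\psi\preceq Ce_Z$. The operators $\rho^{-k}e^{kL}$ converge in norm to the $L^2$-orthogonal projection $\Pi$ onto $\psi$.

Choose $\rho_1\in(\rho,\sqrt\rho)$. For $\xi$ in a small complex ball around $u_*$, the points $y_k=\Gamma^k\xi-u_*$ satisfy $\|y_k\|\le C\rho_1^k$. Hence $y_{k+1}=e^Ly_k+r_k$ with $\|r_k\|\le C\rho_1^{2k}$. It follows that, uniformly on the ball,
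$$\rho^{-k}y_k\longrightarrow\Pi\Bigl(y_0+\sum_{j\ge0}\rho^{-j-1}r_j\Bigr)=:\Psi(\xi)\psi.$$
So $\Psi$ is holomorphic there, and the derivatives converge as well. By Theorem 3.2 (A), the relation $\Psi=\rho^{-k}\Psi\circ\Gamma^k$ extends $\Psi$, together with both limits, to all of $X_Z$.

For $w\succeq0$, the bound (2.2) gives
$$\rho^{-k}D\Gamma^k(\xi)w\succeq\exp\Bigl(-\int_0^\infty\|F'(\Gamma^t\xi)-F'(u_*)\|\,dt\Bigr)\rho^{-k}e^{kL}w.$$
The integral is finite, and letting $k\to\infty$ proves (A).

Finally, $y_{k+1}=U^1_{c_k}y_k$ with uniformly bounded potentials $c_k$. If $\Psi(\xi)>0$, we apply (2.3) to the positive and negative parts of $y_k$. This gives $\rho^{-k}y_{k+1}\succeq(c-o(1))e_Z$ with $c>0$. The case $\Psi(\xi)<0$ is symmetric. ∎

By Lemma 5.1 (B) and Theorem 3.2 (B), the conclusion of Theorem 4.1 holds unless $\Psi$ vanishes on $K$. *For the rest of this section we assume that $\Psi=0$ on the trapping set $K\subset X_Z$.* We will show that $Z(\xi)\ne Z$ for every $\xi\in K$.

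### 5.2 Lie Brackets

Fix a non-zero $g\in G$.

**Proposition 5.2.** *Let $u\in K\cap H^1$, and let $x\in I$ with $g(x)\ne0$. Then there is a $y\in I$ with $g(y)=-g(x)$ and $u(y)=-u(x)$.*

The use of Lie brackets to study reachable sets of analytic systems is classical [SJ]. Here the Laplacian cannot be applied to $g$. We remove it by conjugating with a multiplication operator.

*Proof.* **Step 1.** Let $H=X_Z\cap H^1$. Let $\mathcal A$ be the space of functions $\Theta:H\to\mathbb R$ with $D\Theta(u)w=\int p_\Theta(u)\,w$, where $p_\Theta:H\to H$ is real analytic. A *field* is a map $Y(u)=P(g,u)$, where $P$ is a polynomial with $P(-r,-s)=-P(r,s)$. Fields map $H$ to $H$. We write $Y\Theta(u)=D\Theta(u)Y(u)$.

If $\Theta\in\mathcal A$, then $Y\Theta\in\mathcal A$. Indeed, by symmetry of second derivatives, its gradient is $Dp_\Theta(u)Y(u)+\partial_sP(g,u)\,p_\Theta(u)$. Clearly $\mathcal A$ is also stable under composition with $u\mapsto u+sg$ and $u\mapsto e^{sg^2}u$.

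It is stable under composition with $S^t$ as well. The gradient of $\Theta\circ S^t$ at $u$ is $U^t_c\,p_\Theta(S^tu)$, with $c(r)=F'(S^{t-r}u)$. This potential depends analytically on $u$ in $C([0,t],H^1)$, and $U^t_c$ depends analytically on $c$ by its Duhamel series.

The same formula, applied to $\Psi=\rho^{-1}\Psi\circ\Gamma^1$, shows that $\Psi\in\mathcal A$. In this case $U^1_c$ acts on the measure representing $D\Psi(\Gamma^1u)$. The Duhamel series still converges in $H^1$, because $e^{t\Delta}$ maps measures to $H^1$ with norm $O(t^{-3/4})$.

**Step 2.** Let $\mathcal I$ be the set of $\Theta\in\mathcal A$ which vanish on $K\cap H$, and let $\hat K\subset H$ be their common zero set. Then $\Psi\in\mathcal I$. By Step 1, $\hat K$ is invariant under $S^t$ and under translation by $sg$, since $K\cap H$ is.

Call a field $Y$ *tangent* if $Y\mathcal I\subset\mathcal I$. The tangent fields form a Lie algebra, which contains the constant field $g$. Put
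$$\mathcal B(p,u)=\int\bigl(-p'u'+pF(u)\bigr).$$
Let $\Theta\in\mathcal I$, $u\in\hat K$ and $p=p_\Theta(u)$. Differentiating $\Theta(S^tu)=0$ and letting $t\downarrow0$ gives
$$\mathcal B(p,u)=0.\tag{5.1}$$

Apply (5.1) to $\Theta(\cdot-sg)$ at the point $u+sg$. We get $\mathcal B(p,u+sg)=0$ for all $s$. The coefficient of $s^2$ gives $\int pg^2u=0$, so the field $Y=g^2u$ is tangent.

The analytic function $s\mapsto\Theta(e^{sg^2}u)$ has derivatives $Y^k\Theta(u)=0$ at $s=0$, so it vanishes identically. Thus $\hat K$ is invariant under multiplication by $e^{sg^2}$ for all real $s$. We may therefore apply (5.1) to $\Theta(e^{-sg^2}\cdot)$ at the point $e^{sg^2}u$:
$$0=\mathcal B(e^{-sg^2}p,\,e^{sg^2}u)=\int\Bigl(-(p'-2sgg'p)(u'+2sgg'u)+\beta pu-e^{2sg^2}pu^3\Bigr).$$
Three derivatives in $s$ remove everything but the last term. Hence $g^6u^3$ is tangent.

**Step 3.** Brackets of monomial fields are given by
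$$[g^ku^i,\,g^lu^j]=(j-i)\,g^{k+l}u^{i+j-1}.$$
From $g$ and $g^6u^3$ we obtain $g^7u^2$. Bracketing with $g^7u^2$ raises by one any power $i\ge3$ of $u$. Bracketing with $g^2u$ raises the power of $g$ by two if $i\ne1$. Bracketing with $g$ lowers $i$ by one. So for each $i\ge0$ there is a $k_i$, with $k_i+i$ odd, such that all the fields $g^{k_i+2l}u^i$, $l\ge0$, are tangent.

Let $u\in K\cap H$. By the Weierstrass theorem,
$$D\Psi(u)\bigl[q(g^2)g^{k_i}u^i\bigr]=0$$
for every continuous $q$. We deduce that $D\Psi(u)[P(g,u)]=0$ for every continuous odd $P:\mathbb R^2\to\mathbb R$ which vanishes on a strip around the line $r=0$. To see this, approximate $P$ by odd polynomials, and multiply them by an even cutoff in $r$ which is $0$ near $r=0$ and $1$ on the support of $P$. Each resulting term has the form $q(r^2)r^{k_i}s^i$.

Suppose now that $-(g(x),u(x))$ does not lie on the compact set $\{(g(y),u(y)):y\in\bar I\}$. Let $\chi\ge0$ be a bump at $(g(x),u(x))$ with small support, and put $P(r,s)=\chi(r,s)-\chi(-r,-s)$. Then $P(g,u)\succeq0$ and $P(g,u)\neq0$, which contradicts Lemma 5.1 (A). So the required $y$ exists in $\bar I$. It lies in $I$ because $g$ vanishes on $\partial I=Z$. ∎

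### 5.3 Construction of a Node (Proof of Theorem 4.1)

By Proposition 5.2, $g$ takes both signs on $I$, so $g(I)$ is a non-degenerate interval. Since $g$ has bounded variation, almost all of its level sets are finite (Banach's indicatrix theorem). Hence there are uncountably many $x\in I$ with $g(x)\neq0$ for which the set
$$N(x)=\{y\in I:g(y)=-g(x)\}$$
is finite. Choose among them a countably infinite set $A$ without isolated points. Let $\mathcal T$ be the set of isometries $\tau$ of $\mathbb T$ with $\tau x\in N(x)$ for some $x\in A$. This set is non-empty and countable.

**Lemma 5.3.** *For each $\eta\in K$ there is a $\tau\in\mathcal T$ with $\eta\circ\tau=-\eta$.*

*Proof.* Let $u(t,\cdot)=S^t\eta$ and $\varphi=u(1,\cdot)$. Since $S^1$ is injective and commutes with $\eta\mapsto-\eta\circ\tau$, it suffices to find $\tau$ with $\varphi\circ\tau=-\varphi$. If $\varphi$ is constant, it is zero by Proposition 5.2. So assume that it is not constant.

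For $x\in A$, the product over $y\in N(x)$ of $u(t,y)+u(t,x)$ vanishes for all $t>0$. By analyticity, one factor, say the one with $y=y_x$, vanishes identically.

The analytic function $\varphi$ has finitely many critical values and finite level sets. So we can choose $x_0\in A$ such that $\pm\varphi(x_0)$ are regular values. Take $x_k\to x_0$ in $A\setminus\{x_0\}$ such that $y_{x_k}$ converges to some $y_0$. Then $y_0\in N(x_0)$ and $\varphi(y_0)=-\varphi(x_0)$.

The equation $\varphi(y(x))=-\varphi(x)$ defines an analytic local diffeomorphism with $y(x_0)=y_0$, and $y(x_k)=y_{x_k}$ for large $k$. By the identity theorem,
$$u(t,y(x))=-u(t,x)$$
for all $t>0$ and all $x$ near $x_0$. Differentiate this once in $t$, and separately twice in $x$. Since $F$ is odd, comparing the results gives
$$(y'^2-1)\,u_{xx}(t,y)+y''\,u_x(t,y)=0.\tag{5.2}$$

We claim that $y'^2\equiv1$. If not, then on some interval (5.2) is a first-order linear equation for $u_x(t,\cdot)$ which does not depend on $t$. So $u(t,\cdot)=\alpha(t)+\theta(t)\varphi$ on that interval, and by analyticity on all of $\mathbb T$. For $t$ near $1$, the equation for $u$ then reads
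$$\varphi''=\theta^{-1}\bigl(\dot\alpha+\dot\theta\varphi-F(\alpha+\theta\varphi)\bigr).$$
The right side is a cubic polynomial in $\varphi$, with leading coefficients $\theta^2$ and $3\alpha\theta$. These cannot depend on $t$, because $\varphi$ takes infinitely many values. Thus $\theta\equiv1$ and $\alpha\equiv0$ near $t=1$, and $\varphi''+F(\varphi)=0$. Then $\varphi'^2$ is an even function of $\varphi$. Since $y'=-\varphi'(x)/\varphi'(y)$, we get $y'^2\equiv1$, a contradiction.

So $y(\cdot)$ is the restriction of an isometry $\tau$, and $\tau\in\mathcal T$. By analyticity $\varphi\circ\tau=-\varphi$ on $\mathbb T$. ∎

*Proof of Theorem 4.1.* Let $\xi\in K$. By Lemma 5.3, the complete affine space $\xi+G\subset K$ is covered by the countably many closed affine subspaces $\{\eta:\eta\circ\tau=-\eta\}$. By Baire's theorem one of them is the whole space. So a single $\tau\in\mathcal T$ reverses the sign of $\xi$ and of all the $g_j$. Note that $\tau I\cap I\ne\emptyset$.

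If $\tau$ is a reflection, its centre belongs to $Z(\xi)$. It does not belong to $Z$, because reflections about points of $Z$ change the sign of $e_Z$.

If $\tau$ is the translation by $\ell$, then $\ell$ is an antiperiod of the noise, so we are not in case (P). If $Z=\emptyset$, we are in case (N), and evenness gives $\ell/2\in Z(\xi)$. If there is a point $y\in Z$, then $y+\ell\in Z(\xi)$. Were $y+\ell$ in $Z$, the number $\ell$ would be a multiple of $\pi/m$, and an even multiple because $\tau I\cap I\ne\emptyset$. It would then be a period of $g$ as well as an antiperiod, which is impossible.

In all cases $Z(\xi)\neq Z$. Under the hypothesis of Theorem 4.1, $\Psi$ therefore cannot vanish on $K$, and the theorem follows. ∎

## 6 The Lyapunov Exponents

Here we prove Proposition 4.2 and Theorem 1.2. Let $J^t=D\Phi^t(a(0))$, and put
$$\overline\ell_t=\log\sup_I\frac{J^te_Z}{e_Z},\qquad\underline\ell_t=\log\inf_I\frac{J^te_Z}{e_Z}.$$
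The first is subadditive and the second is superadditive along the time shift. By (2.2), both lie between $-m^2t-\int_0^t\|F'(a)\|\,ds$ and $(\beta-m^2)t$. By (2.3), they differ by at most $C+\int_{t-1}^t\|F'(a)\|\,ds$.

Kingman's theorem shows that $\overline\ell_t/t$ and $\underline\ell_t/t$ converge, almost surely and in $L^1$, to the same constant. This constant is $\lambda_Z$. Indeed, (2.3) gives a random $C$ with $\pm J^1w\preceq C\|w\|J^1e_Z$, so $\underline\ell_t\le\log\|J^t\|_{\mathcal L(X_Z)}\le\overline\ell_t+\log C$. In particular,
$$t^{-1}\,\mathbb E\,\underline\ell_t\le\lambda_Z\le\beta-m^2.\tag{6.1}$$

If $a+w$ is a second solution, then $w$ solves the linear equation with potential
$$F'(a)-3aw-w^2.\tag{6.2}$$

### 6.1 Positive Exponents

We show that $\lambda_Z>0$ implies $a_Z^+\ne a$. Suppose that $a_Z^\pm=a$, and let $w(t)=\Phi^t(a(0)+e_Z)-a(t)$. By Lemma 2.4 (C), $\mathbb E\|w(t)\|^2\to0$. By (2.2), (6.2) and Jensen's inequality,
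$$\mathbb E\,\underline\ell_t\le\log\mathbb E\langle w(t)\rangle+\int_0^t\mathbb E\bigl(3\|a\|\|w\|+\|w\|^2\bigr)\,ds\le o(t).$$
Hence $\lambda_Z\le0$.

### 6.2 Negative and Zero Exponents

Suppose that $\lambda_Z\le0$ and that $w=a_Z^+-a$ is non-zero. We will correct $\log\langle w\rangle$ by a bounded term so that it is nearly a supermartingale when $w$ is small. This will contradict stationarity.

**Step 1.** We pass to times at which the solutions are bounded. Call an even integer $t$ *quiet* if $\|W(s)-W(t-2)\|_{H^1}\le1$ for $s\in[t-2,t]$. These events are independent and have the same positive probability. We condition on $0$ being quiet, which does not affect the future noise, and list the quiet times as $(t_i)_{i\in\mathbb Z}$ with $t_0=0$. The pieces of noise between consecutive quiet times are independent and identically distributed, and their lengths have exponential tails. So the sequence $(a(t_i),w(t_i))$ is stationary.

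By Proposition 2.1 (A) and (2.3), there is an $R\geq1$ such that this sequence takes values in
$$\mathcal S=\bigl\{(\xi,\phi)\in X_{Z_*}\times X_Z:\ \|\xi\|\le R,\ \langle\phi\rangle>0,\ R^{-1}\langle\phi\rangle e_Z\preceq\phi\preceq R\langle\phi\rangle e_Z\bigr\},$$
and $\|a_Z^+(t_i)\|\le R$. For the same reason, given $s=(\xi,\phi)\in\mathcal S$, the sequence $s_i=(\Phi^{t_i}\xi,D\Phi^{t_i}(\xi)\phi)$, $i\ge0$, is a Markov chain in $\mathcal S$.

**Step 2.** We construct the corrected logarithm. Put
$$h_i(s)=\mathbb E\log\langle D\Phi^{t_i}(\xi)\phi\rangle,\qquad c_i=h_i(0,e_Z).$$
By (1.3) and the moment bounds, $\mathbb E\int_0^\infty\|F'(\Phi^t\xi)-F'(\Phi^t0)\|\,dt$ is bounded for $\xi\in X_{Z_*}$ with $\|\xi\|\le R$. So (2.2) gives a constant $C_*$ with
$$|h_i(\xi,\phi)-\log\langle\phi\rangle-c_i|\le C_*\qquad\text{on }\mathcal S.$$
The Markov property $h_{i+k}(s)=\mathbb E\,h_i(s_k)$ now yields $|c_{i+k}-c_i-c_k|\le C_*$. Hence $\bar\lambda=\lim c_i/i$ exists, and $|c_i-i\bar\lambda|\le C_*$.

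The same comparison shows that $i^{-1}\log\langle D\Phi^{t_i}(0)e_Z\rangle\to\lambda_Z\,\mathbb E t_1$ almost surely. This sequence is bounded above by $\beta t_i/i$, which converges in $L^1$. By Fatou's lemma, $\bar\lambda\le\lambda_Z\,\mathbb Et_1\le0$.

Define $V(s)=\liminf_i\,(h_i(s)-i\bar\lambda)$. This function is increasing in $\phi$, and $V(\xi,r\phi)=V(\xi,\phi)+\log r$ for $r>0$. By the above bounds and Fatou's lemma,
$$|V(\xi,\phi)-\log\langle\phi\rangle|\le2C_*,\qquad\mathbb E\,V(s_k)\le V(s)+k\bar\lambda\le V(s).\tag{6.3}$$

**Step 3.** Let $Y_i=V(a(t_i),w(t_i))$. This sequence is stationary, and $|Y_i-\log\|w(t_i)\||\le C$. Let $\mathcal F_0$ be generated by the noise before time $0$. We claim that there are $k\geq1$ and $p,\alpha,C>0$ with
$$\mathbb P(Y_k\le Y_0-2\mid\mathcal F_0)\ge p,\tag{6.4}$$
$$\mathbb E(Y_k-Y_0\mid\mathcal F_0)\le Ce^{\alpha Y_0}\quad\text{on }\{Y_0\le0\}.\tag{6.5}$$

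Take the event of Theorem 3.2 (C), with $\varepsilon$ small and $T$ even, and require also that $T+2$ be quiet. Then $\|w(T+2)\|\le e^{2\beta}\varepsilon\|w(0)\|$. On a part of this event of positive probability, $T+2=t_k$ for one fixed $k$. All these conditions involve only the future noise, so (6.4) follows.

Next, let $s=(a(0),w(0))$. By (2.2) and (6.2),
$$Y_k\le V(s_k)+3\int_0^{t_k}\|a\|\,\|w\|\,dt.$$
Split the integral at $T'=|Y_0|/(2\beta)$. Before $T'$ we use $\|w(t)\|\le Ce^{\beta t+Y_0}$, which contributes at most $Ce^{Y_0/2}$ to the conditional mean. After $T'$ we use the moment bounds, the exponential tail of $t_k$ and the Cauchy–Schwarz inequality, which contribute at most $Ce^{-cT'}$. With (6.3), this proves (6.5).

**Step 4.** For an integer $j\ge1$, let $f_j(y)=\max\{-j-y,0\}$. By (2.2), $Y_k-Y_0$ is integrable. Since $Y_k$ and $Y_0$ have the same law, truncating $f_j$ and using dominated convergence gives
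$$\mathbb E\bigl(f_j(Y_k)-f_j(Y_0)\bigr)=0.$$

We bound the difference $f_j(Y_k)-f_j(Y_0)$ from below. On $\{Y_0\le-j\}$ it is at least $Y_0-Y_k$, and (6.5) applies. On $\{Y_0>-j\}$ it is non-negative. On $\{-j<Y_0\le1-j\}$ its conditional mean is at least $p$, by (6.4). Therefore
$$p\,\mathbb P(-j<Y_0\le1-j)\le C\,\mathbb E\bigl(e^{\alpha Y_0};\,Y_0\le-j\bigr).$$
Summing over $j\ge j_0$ gives
$$p\,\mathbb P(Y_0\le-j_0)\le C\,\mathbb E\bigl(|Y_0|e^{\alpha Y_0};\,Y_0\le-j_0\bigr).$$
For large $j_0$ this forces $\mathbb P(Y_0\le-j_0)=0$.

On the other hand, (6.4) and stationarity give $\mathbb P(Y_0\le y-2)\ge p\,\mathbb P(Y_0\le y)$ for every $y$. So $Y_0$ is unbounded below. This contradiction completes the proof of Proposition 4.2. ∎

### 6.3 Weak Noise (Proof of Theorem 1.2)

The upper bound is contained in (6.1). Let $Z\ne Z_*$ with $m^2<\beta$. For an equilibrium $v\in X_{Z_*}$ of $S^t$, let $\Lambda(v)$ be the top eigenvalue of $\Delta+F'(v)$ on $X_Z$. We first show that $\Lambda(v)>0$.

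We have $\Lambda(0)=\beta-m^2$. If $v\neq0$, then $v$ is not constant, since it vanishes on $Z_*\neq\emptyset$. Its derivative solves $(\Delta+F'(v))v'=0$. If $Z=\emptyset$, then $v'$ is a periodic eigenfunction which changes sign, so the ground state eigenvalue $\Lambda(v)$ is positive. If $Z\ne\emptyset$, then $v$ vanishes at both ends of a component of $I$, and at a point of $Z_*$ inside it. So $v'$ has two zeros in this component, and Sturm's comparison theorem gives $\Lambda(v)>0$.

The equilibria form a compact set, so $\Lambda\ge\Lambda_0>0$ on it. By (2.3), the corresponding normalized eigenfunctions are uniformly comparable to $e_Z$. We can thus fix $T$ such that
$$\log\inf_I\bigl(DS^T(v)e_Z/e_Z\bigr)\ge1$$
for every equilibrium $v\in X_{Z_*}$.

By Proposition 2.1, the measures $\mu_*^\sigma$ belonging to the noises $\sigma W$, $\sigma\le1$, are tight. Any limit point as $\sigma\to0$ is invariant under the gradient flow $S^t$, and so is carried by the equilibria in $X_{Z_*}$. By (2.2), $\underline\ell_T$ is a continuous function of $(a(0),\sigma W)$, and it is bounded in $L^2$ uniformly in $\sigma$. Hence $\liminf_{\sigma\to0}\mathbb E\,\underline\ell_T\ge1$. By (6.1), $\lambda_Z>0$ for small $\sigma$. Since $\mathcal Z$ is finite, the theorem follows. ∎

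## 7 Proofs of the Preliminary Results

*Proof of Proposition 2.1.* Local mild solutions exist by a contraction argument. Let $b=C(1+|z|_T)$ with $C$ large, so that $F(v+\tilde z)\le-v^3/2$ for $v\ge b$. Then $b+t^{-1/2}$ and $b+\|\xi\|$ are supersolutions of the equation for $v$. With the symmetric lower bound, this gives global existence and (A).

Part (B) follows from Gronwall's lemma and from Duhamel's formula on $[t/2,t]$, since $e^{s\Delta}$ maps $C$ to $C^1$ with norm $O(1+s^{-1/2})$.

Analytic dependence of the trajectory on $\xi$ follows from the analytic implicit function theorem [He, Sect. 3.4]. For $S^t$ and $\Gamma^t$ the same proof works in the algebra $H^1$. Injectivity is backward uniqueness: if $c$ is bounded, a solution of $\partial_tw=\Delta w+cw$ which vanishes at one time vanishes at all earlier times [LM]. Part (D) is the space-time analyticity, at positive times, of bounded solutions of the heat equation with a polynomial nonlinearity [TB]. ∎

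*Proof of Lemma 2.2.* If $Z\neq\emptyset$, an element of $X_Z$ is determined by its restriction to one component of $\{e_Z>0\}$, where $U_c^t$ solves the Dirichlet problem. If $Z=\emptyset$, we work on $\mathbb T$. In both cases (2.2) is the maximum principle. The corresponding heat kernel at time $1$ lies between two positive multiples of $e_Z(x)e_Z(y)$. Comparing $c$ with $0$ by means of (2.2) gives (2.3). ∎

*Proof of Lemma 2.3.* By (2.3), $S^1\eta-S^1\xi\succeq ce_Z$ with $c>0$. Let $\vartheta$ be the midpoint of $S^1\xi$ and $S^1\eta$. Every $w\in X_Z\cap C^1$ satisfies $|w|\le C\|w\|_{C^1}|e_Z|$. By Proposition 2.1 (B), the conclusion therefore holds for small neighbourhoods whenever $|W|_1$ and $\|\tilde W(1)\|_{C^1}$ are small.

By (1.2), the stochastic convolution $\tilde W(1)$ lies almost surely in $H^2\subset C^1$. So $(W,\tilde W(1))$ is a centred Gaussian variable in the separable Banach space $C([0,1],H^1)\times C^1$. Such a variable charges every ball around $0$. ∎

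*Proof of Lemma 2.4.* Let $\Phi^{s,t}$ be the flow from time $s$ to time $t>s$. By Proposition 2.1 (B), $\Phi^{s,t}X_Z$ is precompact. The monotone limits
$$a^\pm(s,t)=\lim_{R\to\infty}\Phi^{s,t}(\pm Re_Z)$$
therefore exist in $X_Z$. The functions lying between $-Re_Z$ and $Re_Z$ for some $R$ are dense in $X_Z$, so $a^-(s,t)\preceq\Phi^{s,t}X_Z\preceq a^+(s,t)$. In particular $a^\pm(s,t)$ is monotone in $s$, and we let $a_Z^\pm(t)$ be its limit as $s\to-\infty$.

These limits are stationary solutions, and they enclose every solution in $X_Z$ which is defined for all times. They are factors of the ergodic time shift of the noise, which gives (A). Part (C) follows by stationarity and dominated convergence.

For (B), let $\xi$ have law $\mu$ and be independent of the noise. Then $\Phi^{s,0}\xi$ has law $\mu$, and $\Phi^{s,0}\xi\preceq a^+(s,0)$. Letting $s\to-\infty$ gives the upper inequality. If equality holds, then $\mathbb E\langle a^+(s,0)-\Phi^{s,0}\xi\rangle\to0$. By (2.3), $\mathbb E\|a^+(s,1)-\Phi^{s,1}\xi\|\to0$, so $\mu=\mu_Z^+$. The lower inequality is treated in the same way. ∎
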